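\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\bA}{\mathbb A}
\newcommand{\oo}{\mathfrak o}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Td}{\mathrm{Td}}
\newcommand{\pf}{\noindent{\em Proof. }}
\newcommand{\epf}{\hfill$\square$\medskip}

\begin{document}

\title{\bf Eta-invariants and gap labels of quasicrystals of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The group of gap labels is computed, in every dimension, for cut-and-project sets with a two-dimensional internal space and a canonical or, more generally, admissible polygonal window. Twice a gap label always lies in the module of frequencies. The remaining fractional part comes from $\eta$-invariants of three-dimensional tori and is given by an explicit trilinear form modulo $2$. We exhibit canonical projection tilings of $\R^d$, $d\ge22$, for which it is nonzero. Thus Bellissard's gap-labelling conjecture fails for canonical projection tilings.
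\end{abstract}

\noindent{\bf Keywords}: gap labelling, quasicrystal, cut-and-project set, $K$-theory, Chern character, eta-invariant

\medskip
\noindent{\bf 2020 AMS classification}: Primary 46L80, 52C23, Secondary 19K56, 58J28

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

J.~Bellissard observed \cite{Bel} that the integrated density of states of an aperiodic solid, evaluated on a spectral gap, belongs to a countable group $\cG\subset\R$ independent of the Hamiltonian. This {\em group of gap labels} is the range of the trace on the $K_0$-group of the algebra of observables. It contains the group $\cF$ generated by the frequencies of finite patterns. The gap-labelling conjecture \cite{BHZ} asserts that
\[
\cG=\cF .
\]

The conjecture is known in dimensions $d\le3$, see \cite{Bel,vE,BKL}. Its principal examples are quasicrystals obtained by the cut-and-project method, such as the octagonal tiling treated in \cite{BCL}. Proofs for all $d$ were given in \cite{BBG,BOO,KP}. They express the trace through the Chern character, and it was pointed out in \cite{ADRS} that they require an integrality property of this character which is guaranteed only for $d\le3$. For cut-and-project sets the cohomology has been studied in detail \cite{FHK,Kal,GHK}, but it does not determine the denominators of the Chern character.

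One is therefore led to ask which denominators can occur for quasicrystals of higher dimension. We answer this question for codimension two, that is, for a two-dimensional internal space. The main result is a formula for $\cG$ valid for all $d$. It shows that $\cG/\cF$ is a finite group annihilated by $2$, generated by the values of a trilinear form on the linear relations between three-dimensional tori attached to the sides of the window. The formula proves the conjecture for generic canonical windows and for lattices over rings of integers in which $2$ is unramified. It also disproves the conjecture, and hence the general statement of \cite{BBG,BOO,KP}, for a canonical projection tiling of $\R^d$ in each dimension $d\ge22$. We do not find the least such $d$, and we give no formula in higher codimension.

The proof identifies the $K$-theory of the quasicrystal with the $K$-homology of a torus relative to an arrangement of subtori. For ordinary cohomology such a description is due to Kalugin \cite{Kal} and to G\"ahler, Hunton and Kellendonk \cite{GHK}. A gap label then becomes a characteristic number of a manifold with boundary. Its fractional part is read off from the spectrum of the boundary, in the manner of Atiyah, Patodi and Singer \cite{APS}.

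The material is arranged as follows. Section 1 fixes the definitions and recalls the index formula for the trace. The arrangement of tori is constructed in Section 2. Section 3 contains the computation of the $\eta$-invariants that we need. The formula for $\cG$ is proved in Section 4. The last section is devoted to examples, among them the tilings with a nontrivial fractional part.

\section{Gap labels and the index theorem}

{\bf 1.} Let $V=\R^2$ with the area form $\det$. Let $\Gamma\subset V$ be a dense finitely generated subgroup of rank $N=d+2$, and let $W\subset V$ be a convex polygon, the {\em window}. Put
\[
E=\Gamma\otimes\R,\qquad T=E/\Gamma,
\]
and extend the inclusion $\Gamma\subset V$ to a linear map $\pi:E\to V$. For generic $u\in V$ take the points of the lattice $\Gamma\subset E$ in the strip $\pi^{-1}(W+u)$ and project them to $\ker\pi\simeq\R^d$. The result is a {\em cut-and-project set} of codimension two.

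The window is {\em canonical} if $W=\sum_a[0,1]e_a$ for a basis $e_1,\dots,e_N$ of $\Gamma$. In this case one obtains the vertices of a tiling of $\R^d$ by parallelotopes, the {\em canonical projection tiling} \cite{ODK}.

Denote by $\cH$ the set of all $\Gamma$-translates of the lines containing the sides of $W$. Choose representatives $\ell_1,\dots,\ell_r$ of the $\Gamma$-orbits in $\cH$, and let $\Gamma_i\subset\Gamma$ be the stabilizer of $\ell_i$. Polygons are considered up to sets of measure zero.

\begin{definition}
{\em The window is} admissible {\em if its $\Gamma$-translates generate the Boolean ring of all bounded polygons with sides on lines of $\cH$.}
\end{definition}

Canonical windows are admissible \cite[Chapter I]{FHK}. For our counterexample the following simple case suffices.

\begin{lemma}\label{adm}
If every $\Gamma_i$ has rank at least $2$, then $W$ is admissible.
\end{lemma}

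\pf Since $\Gamma$ is dense, each $x\in V$ has arbitrarily small neighbourhoods which are intersections of translates of $W$. The orbits of $\Gamma_i$ are dense in $\ell_i$. Hence, for $x\in\ell\in\cH$, some translate of $W$ coincides near $x$ with a half-plane bounded by $\ell$. A polygon with sides on $\cH$ therefore belongs locally to the ring generated by the translates. By compactness it belongs to this ring. \epf

From now on $W$ is admissible.

\medskip
{\bf 2.} Let $\widehat V$ be the Stone space of the ring of polygons. It is locally compact and totally disconnected, and there is a proper equivariant map $p:\widehat V\to V$. Each line of $\cH$ divides $\widehat V$ into two open and closed sides. Area is an invariant measure on $\widehat V$ and defines a trace $\tau$ on $C_0(\widehat V)\rtimes\Gamma$.

The algebra of observables of the cut-and-project set is the full corner of this crossed product determined by the indicator function of $W$, see \cite{BHZ,FHK}. Omitting the common normalizing factor $1/\mathrm{area}(W)$, we have
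\[
\cG=\tau_*K_0\bigl(C_0(\widehat V)\rtimes\Gamma\bigr),\qquad
\cF=\tau\bigl(C_c(\widehat V,\Z)\bigr).
\]
In particular, $\cF$ is generated by the areas of polygons with sides on $\cH$.

\medskip
{\bf 3.} Consider the bundle $Y=(\widehat V\times E)/\Gamma$ over $T$. Its top cohomology $H_c^N(Y,\Q)$ is the group of coinvariants $C_c(\widehat V,\Q)_\Gamma$, on which $\tau$ is defined. We use the following form of Connes' Thom isomorphism and measured index theorem \cite{Con1,Con2}.

\begin{theorem}\label{connes}
There is an isomorphism $K_0(C_0(\widehat V)\rtimes\Gamma)\simeq K_c^N(Y)$ under which $\tau_*$ becomes, up to sign, the composition
\[
K_c^N(Y)\xrightarrow{\ \ch\ }H_c^N(Y,\Q)\xrightarrow{\ \tau\ }\R .
\]
\end{theorem}

No integrality of the Chern character is asserted here.

\section{The arrangement of tori and duality in $K$-theory}

{\bf 1.} Let $Q$ be the following space. Start with the disjoint union of the lines of $\cH$. Add a vertex $[z]$ for every intersection point $z$ of two of them. For each line $\ell\in\cH$ through $z$, join $[z]$ by an edge to the point $z$ of $\ell$. Collapsing the edges gives an equivariant map $q:Q\to V$. Let $Z$ be its mapping cylinder.

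The part of $Q$ built from a finite set of lines is homotopy equivalent to the union of these lines. If they are not all parallel, $V$ modulo this union is homotopy equivalent to a wedge of two-spheres, one for each bounded complementary region. Passing to the limit, we see that $H_*(Z,Q)$ is concentrated in degree two, and that winding numbers give an isomorphism
\begin{equation}\label{wind}
H_2(Z,Q)\simeq C_c(\widehat V,\Z).
\end{equation}

The map $t\mapsto(\pi(t),t)$ identifies $T$, up to homotopy, with $(Z\times E)/\Gamma$. Accordingly, we write $(T,\bA)$ for the pair $\bigl((Z\times E)/\Gamma,(Q\times E)/\Gamma\bigr)$. The area form of $V$ vanishes on $Q$, so it defines a class
\[
\omega\in H^2(T,\bA;\R).
\]

The space $Q$ is connected, and $\Gamma$ permutes its added vertices and edges freely. Consequently,
\begin{equation}\label{wedge}
\bA\simeq T_1\vee\dots\vee T_r\vee(\text{a wedge of circles}).
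\end{equation}
Here $T_i\subset T$ is the affine subtorus covered by $t_i+\Gamma_i\otimes\R$, where $\pi(t_i)\in\ell_i$. Relative to the tori $T_i$, the class $\omega$ is represented by the constant form $\pi^*\det$ on $T$, which vanishes on each of them. We denote this form by $\omega$ as well.

For a $K$-homology class $\xi$, let $\ch_2\xi$ be the component of its Chern character in $H_2$.

\begin{proposition}\label{dual}
The groups $\cG$ and $\cF$ are given by
\[
\cG=\langle\omega,\ch_2K_0(T,\bA)\rangle,\qquad
\cF=\langle\omega,H_2(T,\bA;\Z)\rangle .
\]
\end{proposition}

\pf Define $g:\widehat V\times Q\to V$ as follows. On a line $\ell$, let $g(x,\cdot)$ be the unit normal pointing to the side containing $x$. At a vertex $[z]$, let it be the unit bisector of the sector containing $x$, among the sectors cut out by the lines through $z$. Extend it linearly over the edges.

This map is continuous and $\Gamma$-invariant. There are only finitely many directions of lines. Hence there is $\varepsilon>0$ such that, on $\ell$ and on all edges attached to $\ell$, the component of $g(x,\cdot)$ along the above normal is at least $\varepsilon$. Define $f:\widehat V\times Z\to V$ by
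\[
f(x,v)=p(x)-v,\qquad f(x,(\alpha,s))=p(x)-q(\alpha)+s\,g(x,\alpha)
\]
for $v\in V$ and $(\alpha,s)\in Q\times[0,1]$. Then $|f|\ge\varepsilon$ on $Q=Q\times\{1\}$.

Collapse the complement of the open $\varepsilon$-disc in $V$ to a point. We obtain a based $\Gamma$-map from $Z/Q$ to the space of compactly supported maps $\widehat V\to S^2$. For any spectrum $h$ it induces a $\Gamma$-map
\begin{equation}\label{alex}
h\wedge(Z/Q)\longrightarrow\Sigma^2C_c(\widehat V,h),
\end{equation}
where $C_c(\widehat V,h)$ is the spectrum of compactly supported $h$-cohomology. On homotopy groups (\ref{alex}) is the isomorphism (\ref{wind}) tensored with $\pi_*h$. It is therefore an equivalence.

Now take homotopy orbits and apply Poincar\'e duality on the parallelizable manifold $T=B\Gamma$. This yields isomorphisms
\[
h_2(T,\bA)\simeq h_c^N(Y).
\]
They are natural in $h$, so they commute with the Chern character. The integral of the winding number of a relative cycle is its signed area, so $\tau$ corresponds to $\omega$. Both formulas now follow, the first by Theorem \ref{connes} and Bott periodicity. \epf

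{\bf 2.} For odd $j\ge3$ introduce the group of relations
\[
R_j=\ker\Bigl(\bigoplus_{i=1}^r\Lambda^j\Gamma_i\longrightarrow\Lambda^j\Gamma\Bigr).
\]
Write $\rho\in R_j$ as a sum of terms $\gamma_1\wedge\dots\wedge\gamma_j$, where the vectors of each term lie in one $\Gamma_i$. Such a term defines an affine map $T^j=\R^j/\Z^j\to T_i$.

Give these tori their translation invariant stably complex structures. Their union has zero homology class in $T$, and its Chern classes are trivial. The complex bordism of $T$ is torsion free and is detected by characteristic numbers. Hence the union is the boundary of a compact stably complex manifold $M^{j+1}$ mapped to $T$. Put
\begin{equation}\label{label}
I(\rho)=\int_M\omega\wedge\Td(M).
\end{equation}
The integral makes sense because $\omega$ vanishes on $\partial M$. It depends on the choices made, and any choices will do in what follows.

\begin{proposition}\label{gener}
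The group $\cG$ is generated by $\cF$ and the numbers $I(\rho)$, where $\rho\in R_j$ and $j=3,5,\dots$
\end{proposition}

\pf Consider the exact sequence
\[
K_0(T)\longrightarrow K_0(T,\bA)\xrightarrow{\ \partial\ }K_1(\bA)\longrightarrow K_1(T).
\]
The torus $T$ is stably a wedge of spheres, and so is $\bA$ by (\ref{wedge}). The Chern character thus identifies their $K$-homology with their integral homology. It follows that
\[
\mathrm{Im}\,\partial=\ker\bigl(H_1(\bA)\to H_1(T)\bigr)\oplus R_3\oplus R_5\oplus\cdots .
\]
An element of the first summand bounds an oriented surface, whose $K$-homology class has integral $\ch_2$. The elements of $K_0(T)$ also have integral $\ch_2$. By Proposition \ref{dual}, all these classes give labels in $\cF$. Finally, $\rho\in R_j$ is the boundary of the $K$-homology class of $M$, and the label of that class is (\ref{label}). \epf

\section{Eta-invariants of flat tori}

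{\bf 1.} For a self-adjoint Dirac operator $D$ put $\bar\eta=\frac12(\eta(D)+\dim\ker D)$. Let $M$ be a compact even-dimensional $spin^c$ manifold, and let $L$ be a Hermitian line bundle with connection. Suppose that all data are of product type near the boundary. The index theorem of \cite{APS} gives
\begin{equation}\label{aps}
\int_M\ch(L)\wedge\Td(M)\equiv\bar\eta(\partial M,L)\pmod\Z .
\end{equation}

Fix a line bundle $P$ on $\R^2/\Z^2$ with first Chern form $dy\wedge dz$. Let $y,z:T^j\to\R/\Z$ be affine maps. Their linear parts are vectors in $\Z^j$, which we denote by the same letters. Equip $T^j$ with any constant metric and with the translation invariant spin structure.

\begin{proposition}\label{eta}
For odd $j\ge3$ the invariant $\bar\eta(T^j,(y,z)^*P)$ is congruent to $\frac12$ modulo $\Z$ if $j=3$ and $y,z$ are linearly independent modulo $2$. In all other cases it is an integer.
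\end{proposition}

\pf We first show that the fractional part does not depend on the constant metric. Apply (\ref{aps}) to $T^j\times[0,1]$ with a path of constant metrics. The antipodal involution of $T^j$ preserves the metric and the form $dy\wedge dz$, and it reverses orientation. Hence the integral is zero.

After a change of basis of $\Z^j$, the maps $y,z$ depend only on the first two coordinates. We may thus assume that $T^j=T^2\times T^{j-2}$ is a Riemannian product and that the bundle comes from $T^2$. Its degree $n$ on $T^2$ is odd exactly when $y,z$ are independent modulo $2$.

The antipodal involution of $T^{j-2}$ is an orientation reversing isometry preserving the bundle and the spin structure. Therefore $\eta=0$. The square of the Dirac operator is the sum of the squares of the Dirac operators of the two factors. So its kernel has dimension $(h_++h_-)2^{(j-3)/2}$, where $h_\pm$ are the dimensions of the spaces of twisted harmonic half-spinors on $T^2$. Since $h_+-h_-=\pm n$, the assertion follows. \epf

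{\bf 2.} Choose a basis $e_1,\dots,e_N$ of $\Gamma$, with coordinates $y_a:T\to\R/\Z$. Then
\[
\omega=\sum_{a<b}\omega_{ab}\,dy_a\wedge dy_b,\qquad\omega_{ab}=\det(e_a,e_b).
\]
Let $\Delta\subset\R$ be the group generated by the $\omega_{ab}$. It equals $\langle\omega,H_2(T,\Z)\rangle$, so $\Delta\subset\cF$. For integer vectors $y,z$ put $\epsilon(y,z)=1$ if they are independent modulo $2$, and $\epsilon(y,z)=0$ otherwise.

\begin{corollary}\label{frac}
If $j\ge5$, then $I(\rho)\in\Delta$. If $j=3$, then
\[
I(\rho)\equiv\frac12\sum_{S}\sum_{a<b}\omega_{ab}\,\epsilon(y_a|_S,y_b|_S)\pmod\Delta,
\]
where $S$ runs over the boundary tori of $M$.
\end{corollary}

Indeed, $dy_a\wedge dy_b$ is the Chern character form of $(y_a,y_b)^*P-1$. Evaluate $\int_Mdy_a\wedge dy_b\wedge\Td(M)$ modulo $\Z$ by (\ref{aps}) and Proposition \ref{eta}. Then multiply by $\omega_{ab}$ and sum.

\section{The main theorem}

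Let $*$ be a commutative biadditive product on $\Gamma/2\Gamma$ such that $\gamma*\gamma=\gamma$ for all $\gamma$. Coordinatewise multiplication in any basis is an example. Define a symmetric trilinear form with values in $\Delta/2\Delta$ by
\[
\Theta(\gamma_1,\gamma_2,\gamma_3)=\det(\gamma_1*\gamma_2,\gamma_3)+\det(\gamma_2*\gamma_3,\gamma_1)+\det(\gamma_3*\gamma_1,\gamma_2).
\]
It satisfies
\begin{equation}\label{diag}
\Theta(\gamma,\gamma,\delta)=\det(\gamma,\delta).
\end{equation}
The determinant vanishes on each $\Gamma_i$. Hence $\Theta$ is alternating on each $\Gamma_i$, and summation over $i$ defines a homomorphism
\[
\Theta:R_3\longrightarrow\Delta/2\Delta .
\]
This homomorphism does not depend on $*$. In fact, by (\ref{diag}) the forms obtained from two products differ by an alternating form on the whole of $\Gamma$, and such a form annihilates $R_3$.

\begin{theorem}\label{main}
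For a cut-and-project set of codimension two with an admissible window, in any dimension $d$,
\[
\cG=\cF+\tfrac12\,\Theta(R_3).
\]
\end{theorem}

The elements of $\frac12\Theta(R_3)$ are defined modulo $\Delta\subset\cF$, so the right-hand side is a well-defined subgroup of $\R$.

\medskip
\pf By Proposition \ref{gener} and Corollary \ref{frac}, it is enough to prove that
\begin{equation}\label{goal}
\sum_{a<b}\omega_{ab}\,\epsilon(y_a|_S,y_b|_S)\equiv\Theta(\gamma_1,\gamma_2,\gamma_3)\pmod{2\Delta}
\end{equation}
for the torus $S$ spanned by $\gamma_1,\gamma_2,\gamma_3\in\Gamma_i$. We use coordinatewise multiplication in the basis $e_a$.

The indicator function of $\F_2^3\setminus\{0\}$ is the polynomial
\[
\nu(y)=1+(1+y^1)(1+y^2)(1+y^3),
\]
where superscripts denote components. Counting the nonzero vectors among $y,z,y+z$, we find that modulo $2$
\begin{align*}
\epsilon(y,z)&\equiv\nu(y)+\nu(z)+\nu(y+z)\\
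&\equiv\sum_{k<l}(y^kz^l-z^ky^l)+\sum_{\rm cyclic}(y^1y^2z^3-z^1z^2y^3).
\end{align*}
Take for $y^k$ and $z^k$ the $a$th and $b$th coordinates of $\gamma_k$, multiply by $\omega_{ab}$, and sum over $a<b$. The first sum becomes $\sum_{k<l}\det(\gamma_k,\gamma_l)$, which is zero because the three vectors are parallel in $V$. The second becomes $\Theta(\gamma_1,\gamma_2,\gamma_3)$. This is (\ref{goal}). \epf

\begin{corollary}\label{two}
The quotient $\cG/\cF$ is finite, and $2\cG\subset\cF$.
\end{corollary}

\section{Examples}

{\bf 1.} If all $\Gamma_i$ have rank at most two, then $R_3=0$ and $\cG=\cF$. This is the case for the canonical window when the coordinates of $e_1,\dots,e_N$ are algebraically independent, since each stabilizer is then cyclic. So the conjecture holds for generic canonical tilings of codimension two in all dimensions.

\medskip
{\bf 2.} For arithmetic lattices the stabilizers are large and $R_3$ need not vanish. The form $\Theta$ may vanish on it nevertheless.

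\begin{proposition}
Let $\mathcal O$ be the ring of integers of a number field $K\subset\R$, $K\ne\Q$, in which $2$ is unramified. Then $\cG=\cF$ for $\Gamma=\mathcal O^2$ and every admissible window.
\end{proposition}

\pf The ring $\mathcal O/2$ is a product of finite fields, so extraction of square roots is a ring automorphism. We may therefore use the product
\[
(x,y)*(x',y')=\bigl(\sqrt{xx'},\sqrt{yy'}\bigr).
\]
A nonzero $\Gamma_i$ is an $\mathcal O$-module direct summand of rank one. Its reduction modulo $2$ is generated by a single vector $v$. We have $tv*t'v=\sqrt{tt'}\,v$, and so $\Theta$ vanishes identically on $\Gamma_i$. \epf

{\bf 3.} We now pass to a field in which $2$ ramifies. Put
\[
\zeta=2\cos\frac{2\pi}7,\qquad\theta=\sqrt2,\qquad\beta=\sqrt[4]2,
\]
\[
\oo=\Z[\zeta],\qquad A=\oo\oplus\theta\oo,\qquad B=A\oplus\beta A .
\]
These subrings of $\R$ have ranks $3$, $6$ and $12$. The minimal polynomial $x^3+x^2-2x-1$ of $\zeta$ is irreducible modulo $2$, so $\oo/2=\F_8$. Let $\sigma$ be the automorphism of $A$ with $\sigma\zeta=\zeta^2-2$ and $\sigma\theta=\theta$. Then
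\begin{equation}\label{frob}
\sigma a\equiv a^2\pmod2,\qquad a\in\oo .
\end{equation}

Choose representatives $a_1,\dots,a_8\in\oo$ of the elements of $\F_8$ and set
\[
b_j=a_j^2+a_j^5,\qquad s_j=a_j+b_j\theta,\qquad v_j=(1,s_j),\qquad v_\infty=(0,1).
\]
Let $u_1,\dots,u_{12}$ be a basis of $B$, and let $k\mapsto j(k)$ be any surjection $\{1,\dots,12\}\to\{1,\dots,8\}$. The $24$ vectors
\begin{equation}\label{basis}
u_kv_{j(k)},\qquad u_kv_\infty\qquad(1\le k\le12)
\end{equation}
form a basis of $B^2$. Given $d\ge22$, add to them $d-22$ vectors $t_lv_\infty$, where the real numbers $t_l$ are algebraically independent. Let $\Gamma$ be the group with this basis, and let $W$ be the canonical window.

The window is an $18$-gon with vertices in $\Gamma$. The set $\cH$ consists of the nine orbits of the lines $\R v_j$, $j=1,\dots,8,\infty$. Their stabilizers contain $Bv_j$, so $W$ is admissible by Lemma \ref{adm}.

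\begin{theorem}\label{counter}
For this canonical projection tiling of $\R^d$ the number $2^{-1/4}$ belongs to $\cG$ but not to $\cF$.
\end{theorem}

The proof occupies the next two lemmas. A prime denotes localization at $2$, that is, the tensor product with $\Z_{(2)}$. The ring $A'$ is local, with maximal ideal $\theta A'$ and residue field $\F_8$. Note that $2^{-1/4}=\beta\theta/2$.

\begin{lemma}
$\beta\theta/2\notin\cF$.
\end{lemma}

\pf The differences $s_i-s_j$, $i\ne j$, are units of $A'$. Hence all intersection points of lines of $\cH$ have coordinates in the polynomial ring $B'[t]$ in the numbers $t_l$. For an element of $(B\otimes\Q)[t]$, write its constant term as $x_0+\beta x_1$ with $x_0,x_1\in A\otimes\Q$. Let $\lambda$ be the additive map sending this element to $x_1$.

By Green's formula, the area of a polygon with sides on $\cH$ is a signed sum of numbers
\[
\tfrac12s_jx^2+hx,\qquad x,h\in B'[t].
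\]
If $x$ has constant term $x_0+\beta x_1$, then $\lambda(\frac12s_jx^2)=s_jx_0x_1\in A'$. Also $\lambda(hx)\in A'$. Thus $\lambda(\cF)\subset A'$, whereas $\lambda(\beta\theta/2)=\theta/2\notin A'$. \epf

\begin{lemma}
There is a relation $\rho\in R_3$ with $\Theta(\rho)=\beta\theta$.
\end{lemma}

\pf We may work over $\Z_{(2)}$ and clear an odd denominator at the end.

\smallskip
a) {\em Choice of coefficients.} Put $n_j=a_j^2-2b_j^2$. We claim that there are $c_1,\dots,c_8\in A'$ such that
\begin{equation}\label{sys}
\sum_{j=1}^8c_j\,\bigl(1,\ a_j,\ b_j,\ n_j,\ \sigma s_j,\ a_j\sigma s_j,\ b_j\sigma s_j\bigr)=0,\qquad
\sum_{j=1}^8c_ja_jb_j=1 .
\end{equation}
An equivalent system is obtained if the fifth entry is replaced by
\[
\frac{\sigma s_j-n_j}\theta=\sigma b_j+\theta\,\frac{\sigma a_j-a_j^2+2b_j^2}2 ,
\]
which lies in $A$ by (\ref{frob}). Modulo $\theta$, the eight rows of the resulting square matrix are the following functions of $a\in\F_8$, where $b=a^2+a^5$:
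\[
1,\quad a,\quad b,\quad a^2,\quad b^2,\quad a^3,\quad a^2b,\quad ab .
\]
Since $a^8=a$, we have
\[
b=a^2+a^5,\qquad b^2=a^3+a^4,\qquad a^2b=a^4+a^7,\qquad ab=a^3+a^6 .
\]
So the rows span the same space as $1,a,\dots,a^7$, which is the space of all functions on $\F_8$. The matrix is therefore invertible over the local ring $A'$, and the claim follows. Put also
\[
c_\infty=-\sum_{j=1}^8c_jn_j\,\sigma s_j .
\]

b) {\em A symmetric tensor over $\oo'$.} The module $U=(A')^2$ has the $\sigma$-invariant $\oo'$-basis
\[
f_1=(1,0),\quad f_2=(\theta,0),\quad f_3=(0,1),\quad f_4=(0,\theta).
\]
In $U\otimes_{\oo'}U\otimes_{\oo'}U$ consider the tensor
\[
w=\sum_{j=1,\dots,8,\infty}w_j,\qquad w_j=v_j\otimes\theta v_j\otimes c_j\sigma v_j .
\]
For finite $j$ the vectors $v_j$ and $\theta v_j$ have coordinates $(1,0,a_j,b_j)$ and $(0,1,2b_j,a_j)$. The coordinates of $v_j\wedge\theta v_j$, in lexicographic order, are
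\[
1,\quad2b_j,\quad a_j,\quad-a_j,\quad-b_j,\quad n_j .
\]
Moreover, $v_\infty\wedge\theta v_\infty=f_3\wedge f_4$. By (\ref{sys}) and the choice of $c_\infty$,
\[
\sum_j(v_j\wedge\theta v_j)\otimes c_j\sigma v_j=0 .
\]
In other words, $w$ is symmetric in its first two factors.

Define an additive map to $A/2$ by
\[
\psi\Bigl(\sum_{k,l}f_k\otimes f_l\otimes\delta_{kl}\Bigr)=\sum_k\det(f_k,\delta_{kk}).
\]
The diagonal coordinates of $v_j\otimes\theta v_j$ are $(0,0,2a_jb_j,a_jb_j)$ for finite $j$, and they vanish for $j=\infty$. The last equation of (\ref{sys}) gives
\begin{equation}\label{psi}
\psi(w)=\theta\sum_{j=1}^8c_ja_jb_j=\theta .
\end{equation}

c) {\em Passage to tensors over $\Z_{(2)}$.} Let $U^{\otimes3}$ be the tensor cube over $\Z_{(2)}$, and define
\[
\kappa:U^{\otimes3}\longrightarrow U\otimes_{\oo'}U\otimes_{\oo'}U,\qquad
\kappa(\gamma\otimes\gamma'\otimes\delta)=\gamma\otimes\gamma'\otimes\sigma\delta .
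\]
The ring $\oo'$ is an unramified Galois extension of $\Z_{(2)}$. Hence $(\oo')^{\otimes3}$ is a product of nine copies of $\oo'$. Let $e$ be the idempotent of the factor given by $x\otimes y\otimes z\mapsto xy\,\sigma z$. It is invariant under the transposition of the first two factors.

The map $\kappa$ restricts to an isomorphism on $eU^{\otimes3}$ and commutes with this transposition. It carries $e(A'v_j)^{\otimes3}$ onto $A'v_j\otimes_{\oo'}A'v_j\otimes_{\oo'}A'\sigma v_j$. Thus the $w_j$ lift to tensors $\widetilde w_j\in(A'v_j)^{\otimes3}$ whose sum $\widetilde w$ is symmetric in the first two factors.

Apply to each $\widetilde w_j$ the map $\gamma\otimes\gamma'\otimes\delta\mapsto\gamma\wedge\gamma'\wedge\beta\delta$. We obtain elements of $\Lambda^3\Gamma_j'$ whose sum in $\Lambda^3\Gamma'$ is zero. They form a relation $\rho\in R_3'$.

\smallskip
d) {\em Evaluation of $\Theta$.} Let $*$ be coordinatewise multiplication in a basis adapted to the decomposition
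\[
\Gamma=A^2\oplus\beta A^2\oplus\bigoplus_l\Z t_lv_\infty .
\]
Products of vectors from different summands vanish. Hence $\Theta(\rho)=\beta\Psi(\widetilde w)$, where
\[
\Psi(\gamma\otimes\gamma'\otimes\delta)=\det(\gamma*\gamma',\delta)\in A/2 .
\]
The tensors symmetric in the first two factors are spanned by those of the form $\gamma\otimes\gamma\otimes\delta$. If $\gamma=\sum_kx_kf_k$, then by (\ref{frob})
\[
\psi\kappa(\gamma\otimes\gamma\otimes\delta)=\sum_kx_k^2\det(f_k,\sigma\delta)
=\det(\sigma\gamma,\sigma\delta)=\sigma\Psi(\gamma\otimes\gamma\otimes\delta).
\]
Together with (\ref{psi}) this gives $\sigma\Psi(\widetilde w)=\theta$. Since $\sigma\theta=\theta$, we conclude that $\Theta(\rho)=\beta\theta$. \epf

By Theorem \ref{main} the last lemma implies that $\beta\theta/2\in\cG$. This completes the proof of Theorem \ref{counter}. In particular, the factor $2$ in Corollary \ref{two} cannot be removed.

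\medskip
{\bf 4.} The failure of the conjecture can be seen in the spectrum of an operator.

\begin{corollary}
For each $d\ge22$ there is a canonical projection tiling of $\R^d$, and on its vertices a self-adjoint matrix Hamiltonian of finite range with coefficients determined by local patterns, with the following property. The Hamiltonian has a spectral gap on which the integrated density of states is not an integer combination of pattern frequencies.
\end{corollary}

Indeed, by Theorem \ref{counter} some projection $\Pi$ in a matrix algebra over the algebra of observables has trace outside $\cF$. The operators described in the corollary are dense in the self-adjoint part of this matrix algebra. Choose one of them, $H$, with $\|H-(1-2\Pi)\|<\frac12$. Then zero lies in a gap of $H$, and the negative spectral projection of $H$ is homotopic to $\Pi$. The integrated density of states per vertex on this gap is therefore $\tau(\Pi)/\mathrm{area}(W)$.

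\end{document}
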